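\documentclass[a4paper,12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mk}{\mathfrak}
\newcommand{\wh}{\widehat}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title[On affine-invariant random subsets of $\Z^d$]{On affine-invariant random subsets of $\Z^d$\\ and their nilmanifold models}
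\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\geq 2$ we classify the random subsets of $\Z^d$ whose law is invariant under $\ASL_d(\Z)$. The ergodic ones are exactly those obtained by keeping each point $t$ independently with probability $F(At,g(t))$, where $A$ is a Haar-random element of $\ASL_d(\wh\Z)$, $g$ is a Haar-random polynomial map into an inverse limit of filtered nilmanifolds, and $F$ is a Borel function. This settles the case $d=2$, left open by Fr\k{a}czyk and Machado. For $d\geq 3$ it gives an exact representation in place of their approximation theorem, and we show that the tori in their statement must be replaced by nilmanifolds. The proof avoids property (T) by refining finite-dimensional factors into ones on which the whole affine group acts. We also observe that Marklof's Farey process disproves the two conjectures of Fr\k{a}czyk and Machado on $\ASL_d(\R)$-invariant point processes.
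\end{abstract}

\maketitle

\section{Introduction}

\noindent By de Finetti's theorem, a random subset of a countably infinite set whose law is invariant under all permutations is a mixture of Bernoulli sets. When the symmetry group is much smaller, algebraic examples appear, and describing them has become a task for higher-order ergodic theory. Thus Frantzikinakis \cite{Fra} showed that stationary processes on $\Z$ that are invariant under dilations are built from Bernoulli systems and nilsystems. Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGSaff} represented affine-invariant processes on $\mathbb{F}_2^\omega$ by random morphisms into a compact nilspace.

This paper concerns the group $\ASL_d(\Z)$ of maps $t\mapsto \gamma t+x$ with $\gamma\in\SL_d(\Z)$ and $x\in\Z^d$. We call a random subset of $\Z^d$ \emph{invariant} if its law on $\{0,1\}^{\Z^d}$ is invariant under this group, and \emph{ergodic} if this law is moreover ergodic for the group. The problem of classifying such sets was raised by Fr\k{a}czyk and Machado \cite{FM}. It is the lattice version of Marklof's problem of classifying $\ASL_d(\R)$-invariant point processes on $\R^d$, which was solved for cut-and-project sets by R\"uhr, Smilansky and Weiss \cite{RSW}. The main theorem of \cite{FM} asserts that for $d\geq 3$ every invariant random subset can be approximated by sets sampled from random polynomial maps into tori. Its proof uses property (T) and superrigidity, both of which fail for $\SL_2(\Z)$, and the case $d=2$ is left open there.

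We solve the classification problem for all $d\geq 2$. Stating the answer requires three definitions. We use multi-index notation $t^c=t_1^{c_1}\cdots t_d^{c_d}$ and $|c|=c_1+\cdots+c_d$.

\begin{defn}\label{def:nil}
A \emph{filtered nilmanifold} is a space $X=G/\Gamma$, where $G$ is a connected, simply connected nilpotent Lie group and $\Gamma$ is a lattice, together with a filtration $G_\bullet$. This is a sequence $G=G_0=G_1\geq G_2\geq\cdots$ of closed connected rational subgroups, eventually trivial, with $[G_i,G_j]\subset G_{i+j}$. Let $\mk g_i$ be the Lie algebra of $G_i$. We write $\poly(G_\bullet)$ for the set of maps $p:\Z^d\to G$ of the form
\begin{equation}\label{eq:poly}
p(t)=\exp\Big(\sum_c t^cZ_c\Big),\qquad Z_c\in\mk g_{|c|},
\end{equation}
and $\poly(\Gamma)$ for the set of those with values in $\Gamma$. We put $\mc P(X)=\poly(G_\bullet)/\poly(\Gamma)$.
\end{defn}

\noindent Under pointwise multiplication, $\poly(G_\bullet)$ is a connected, simply connected nilpotent Lie group, with Lie algebra $\mk p=\bigoplus_c t^c\mk g_{|c|}$. The subgroup $\poly(\Gamma)$ is discrete. For each rational $Z\in\mk g_{|c|}$ it contains $\exp(Dt^cZ)$ for some integer $D\geq 1$, so it is a lattice. Hence $\mc P(X)$ is a nilmanifold, and its points define maps $g:\Z^d\to X$. Precomposition with an element of $\ASL_d(\Z)$ is an automorphism of $\poly(G_\bullet)$ preserving $\poly(\Gamma)$, so it preserves the Haar probability measure on $\mc P(X)$. If $g$ has this law, then each $g(t)$ is Haar distributed on $X$.

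\begin{defn}\label{def:pro}
A \emph{bonding map} from a filtered nilmanifold $G'/\Gamma'$ to a filtered nilmanifold $G/\Gamma$ is a continuous homomorphism $\theta:G'\to G$ such that $\theta(\Gamma')\subset\Gamma$ and $\theta(G_i')=G_i$ for all $i$. A \emph{pro-nilmanifold} is an inverse limit $X=\varprojlim X_j$ of a sequence of filtered nilmanifolds along bonding maps. We put $\mc P(X)=\varprojlim\mc P(X_j)$.
\end{defn}

\noindent A bonding map induces a surjection $\poly(G'_\bullet)\to\poly(G_\bullet)$. The Haar measures at the different levels are therefore compatible, and they define Haar measures on $X$ and on $\mc P(X)$. Periodic phenomena are accounted for by the profinite completion $\wh\Z$ of $\Z$, and by the compact group $\ASL_d(\wh\Z)$, which acts on $\wh\Z^d\supset\Z^d$.

\begin{defn}\label{def:model}
Let $X$ be a pro-nilmanifold and let $F:\wh\Z^d\times X\to[0,1]$ be a Borel function. Let $A\in\ASL_d(\wh\Z)$ and $g\in\mc P(X)$ be Haar-random, let $U_t$, $t\in\Z^d$, be uniform in $[0,1]$, and suppose that all these variables are independent. We define
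\[
\Lambda(X,F)=\{t\in\Z^d:\ U_t<F(At,g(t))\}.
\]
\end{defn}

\noindent The law of $(A,g,U)$ is preserved when all three maps are precomposed with the same element of $\ASL_d(\Z)$. So $\Lambda(X,F)$ is invariant. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\geq 2$. A random subset of $\Z^d$ is invariant and ergodic if and only if it has the same law as $\Lambda(X,F)$, for some pro-nilmanifold $X$ and some Borel function $F:\wh\Z^d\times X\to[0,1]$.
\end{theorem}

\noindent By ergodic decomposition, the invariant random subsets are exactly the mixtures of the sets $\Lambda(X,F)$. Approximating $F$ gives a finite-dimensional version, in the form considered in \cite{FM}.

\begin{corollary}\label{cor:approx}
Let $d\geq 2$, let $\Lambda$ be an ergodic invariant random subset of $\Z^d$, and let $\epsilon>0$. Then there are a filtered nilmanifold $X'$, an integer $q\geq1$, a continuous function $F':(\Z/q\Z)^d\times X'\to[0,1]$, and an $\ASL_d(\Z)$-invariant coupling of $\Lambda$ with $\Lambda'=\Lambda(X',F')$, such that $\PP(0\in\Lambda\triangle\Lambda')\leq\epsilon$.
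\end{corollary}

It is natural to ask whether tori would suffice here. Let us call a random set \emph{toral} if it is obtained by keeping each $t$ independently with probability $f(P(t))$, where $P$ is a random polynomial map of bounded degree from $\Z^d$ to a torus $\T^m$, the law of $P$ is translation invariant, and $f:\T^m\to[0,1]$ is Borel.

\begin{proposition}\label{prop:tori}
For every $d\geq 2$ there are an ergodic invariant random set $\Lambda\subset\Z^d$ and $c>0$ such that $\PP(0\in\Lambda\triangle\Lambda')\geq c$ for every toral set $\Lambda'$ and every translation-invariant coupling of $\Lambda$ and $\Lambda'$.
\end{proposition}

\noindent The approximating processes of \cite[Definition 1.1]{FM} are toral. (We read that definition as requiring the law of the polynomial to be translation invariant, since this is what makes those processes stationary.) Hence \cite[Theorem 1.2]{FM} does not hold as stated in the arXiv preprint, and Corollary \ref{cor:approx} gives a corrected form of it. None of our proofs relies on \cite{FM}.

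Fr\k{a}czyk and Machado also make two conjectures about an $\ASL_d(\R)$-invariant point process on $\R^d$. The first says that, unless the process is Poisson, it almost surely meets some random cut-and-project set in some invariant coupling \cite[Conjecture 1.5]{FM}. The second says that the process is Poisson whenever the translations act on it in a weakly mixing way \cite[Conjecture 1.6]{FM}. A process introduced by Marklof \cite{Mar} refutes both.

\begin{proposition}\label{prop:farey}
For every $d\geq 2$ there is an $\ASL_d(\R)$-invariant point process $\mc F$ on $\R^d$ which is mixing under translations and is not Poisson. Moreover, in every translation-invariant coupling of $\mc F$ with a random cut-and-project set $\mc S$, almost surely $\mc F\cap\mc S=\emptyset$.
\end{proposition}

The main obstacle to Theorem \ref{thm:main} is identified in \cite{FM}. Host--Kra theory provides finite-dimensional factors for the translation action, but the action of $\SL_d(\Z)$ need not descend to them. It is to overcome this that property (T) is needed there. An obstacle of the same kind was met by Candela, Gonz\'alez-S\'anchez and Szegedy in \cite{CGS}, where a finite-rank factor of a nilspace may fail to be consistent with given translations. Their remedy is to refine the factor, starting from the diagonal product of its translates, and to use nilpotency to keep the rank finite. They then upgrade a whole inverse system in this way, one level at a time.

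Our construction has a similar shape. Given a nilfactor $\pi$ for the translation action $T$, the diagonal product $(\pi\circ T^t)_{t\in\Z^d}$ of all its translates lies in a finite-dimensional space $\mc P(X)$, and the whole affine group acts on that space. In Section \ref{sec:factor} we upgrade a sequence of nilfactors, level by level, to a tower in which the relevant points of the spaces $\mc P(X_j)$ are irrational. In Section \ref{sec:equi} we show that the affine orbits of irrational points are equidistributed. Section \ref{sec:HK} contains the reduction to nilfactors, and Section \ref{sec:main} completes the proof. We begin with the examples behind Propositions \ref{prop:tori} and \ref{prop:farey}.

Throughout, $d\geq2$, $[N]=\{1,\ldots,N\}$ and $e(s)=e^{2\pi is}$. A sequence indexed by $\Z^r$ is \emph{well distributed} if it is equidistributed along every F\o lner sequence.

\section{Two instructive examples}\label{sec:examples}

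\noindent The first example shows why non-abelian groups occur in Theorem \ref{thm:main}.

\begin{example}\label{ex:heis}
Let $X=H/\Gamma$ be the Heisenberg nilmanifold, filtered by the lower central series. Parametrize the centre $[H,H]$ as $(z_s)_{s\in\R}$, with $z_s\in\Gamma$ if and only if $s\in\Z$. Fix a non-zero continuous function $\psi:X\to\mathbb{C}$ with $|\psi|\leq1$ and $\psi(z_sx)=e(s)\psi(x)$. Let $\Lambda=\Lambda(X,F)$, where $F=(1+\operatorname{Re}\psi)/2$ does not depend on the coordinate in $\wh\Z^d$.
\end{example}

\begin{proof}[Proof of Proposition \ref{prop:tori}]
The set $\Lambda$ of Example \ref{ex:heis} is ergodic by Theorem \ref{thm:main}, whose proof does not use this section. Since $\int\psi=\int\psi^2=0$, we have
\[
\E\big[1_{0\in\Lambda}\,\overline{\psi(g(0))}\big]=\tfrac14\int_X|\psi|^2=:c>0 .
\]
Let $\Lambda'=\{t:U'_t<f(P(t))\}$ be a toral set, coupled with $\Lambda$ in a translation-invariant way. Taking the relatively independent joining over this coupling, we may assume that $(g,U)$ and $(P,U')$ have a translation-invariant joint law. It suffices to show that $\E[1_{0\in\Lambda'}\overline{\psi(g(0))}]=0$.

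Consider the shift by the first basis vector $e_1$. It acts unipotently on the spaces containing $g$ and $P$, so the system formed by $(g,P)$ has zero entropy. The system formed by $U'$ is Bernoulli. By Furstenberg's disjointness theorem \cite{Fur}, the variables $U'$ and $(g,P)$ are independent. Hence the expectation in question equals $\E[f(P(0))\overline{\psi(g(0))}]$. We can approximate $f$ by trigonometric polynomials in the $L^1$ norm given by the law of $P(0)$. By stationarity and bounded convergence, it is then enough to show that for almost every $g$ we have
\begin{equation}\label{eq:orth}
\E_{n\in[N]}\ e(Q(n))\,\overline{\psi(g(ne_1))}\to0\quad\text{for every real polynomial }Q.
\end{equation}

The projection of $g(ne_1)$ to the horizontal torus $\T^2$ is an affine function of $n$ with Haar-random slope. So almost surely it is dense along every infinite arithmetic progression. Fix such a $g$, and any $Q$. By Leibman's theorem \cite[Theorem B]{Lei1}, there is $q\geq1$ such that along each residue class mod $q$ the sequence $(g(ne_1),Q(n))\in X\times\T$ is well distributed in a closed orbit of a connected subgroup $L\leq H\times\R$. This orbit projects onto $\T^2$, so $L$ projects onto $H/[H,H]$. It follows that $[L,L]=[H,H]\times\{0\}$. The element $(z_s,0)\in L$ multiplies the function $(x,u)\mapsto e(u)\overline{\psi(x)}$ by $e(-s)$, so this function has integral $0$ on the orbit. This proves \eqref{eq:orth}.
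\end{proof}

The second example is the scaling limit of the multidimensional Farey sequence, found in \cite{Mar}. Our only contribution here is to note its bearing on the conjectures.

\begin{example}\label{ex:farey}
Let $\mc L$ be a Haar-random lattice of covolume $1$ in $\R^d\times\R$, and let
\[
\mc F=\{w/h:\ (w,h)\text{ is a primitive vector of }\mc L,\ 0<h<1\}\subset\R^d .
\]
This set is locally finite, because its points in a bounded region come from a bounded part of $\mc L$. Distinct primitive vectors with $0<h<1$ give distinct points.
\end{example}

\begin{proof}[Proof of Proposition \ref{prop:farey}]
Embed $\ASL_d(\R)$ in $\SL_{d+1}(\R)$ by letting $x\mapsto Bx+b$ act as $(w,h)\mapsto(Bw+hb,h)$. The map $\mc L\mapsto\mc F$ is equivariant, so $\mc F$ is invariant. The translations form a closed non-compact subgroup of $\SL_{d+1}(\R)$, so their action is mixing by the Howe--Moore theorem \cite{HM}.

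With positive probability, $\mc L$ has a basis containing vectors $(w,h)$ and $(w',h')$ with $h,h'>0$ and $h+h'<1$. Then $w/h$, $w'/h'$ and $(w+w')/(h+h')$ are three distinct collinear points of $\mc F$. A stationary Poisson process in dimension $d\geq2$ almost surely has no such triple. So $\mc F$ is not Poisson.

Next we claim that almost surely the points of $\mc F$ are linearly independent over $\Q$. Write $\mc L=M\Z^{d+1}$, and let $r,s$ be the first and last rows of $M$. A non-trivial rational relation gives an equation
\[
\sum_{i=1}^kc_i\,\frac{r\cdot a_i}{s\cdot a_i}=0,
\]
with $c_i\in\Q\setminus\{0\}$ and pairwise non-proportional $a_i\in\Z^{d+1}\setminus\{0\}$. The left side is a non-zero rational function of $(r,s)$, since it has a pole along $s\cdot a_1=0$. As $M$ ranges over $\SL_{d+1}(\R)$, the pair $(r,s)$ ranges over an open set. So the equation holds only on a Haar-null set of $M$. There are countably many such equations, and the claim follows.

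A cut-and-project set $\mc S$ is the projection to $\R^d$ of the points of a translated lattice in $\R^d\times\R^{m}$ that lie in $\R^d\times W$, for a compact set $W$. Since $W-W$ is bounded, the set $\mc S-\mc S$ has $O(R^d)$ points in the ball $B_R$. By the claim, any $k$ points of $\mc F$ have $k(k-1)$ distinct non-zero differences. Hence $|\mc F\cap\mc S\cap B_R|=O(R^{d/2})$. In a translation-invariant coupling, $\mc F\cap\mc S$ is thus a stationary point process that almost surely has density zero. By the ergodic theorem it is almost surely empty.
\end{proof}

\section{Invariant random sets are governed by their Host--Kra factors}\label{sec:HK}

\noindent In this section we show that the law of an invariant random set is determined by a single function on its Host--Kra factor of infinite order. This reduction is essentially due to Fr\k{a}czyk and Machado \cite{FM}, who use the concatenation theorems of \cite{TZ}. We give a short proof which uses instead the positive density of primitive vectors.

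Let $T$ be a measure-preserving action of $\Z^r$ on a standard probability space $(\Omega,\mu)$, not necessarily ergodic. For a bounded real function $h$ we write $T^vh=h\circ T^v$. The Host--Kra seminorms \cite{HK,HKbook} are given by
\begin{equation}\label{eq:seminorm}
\|h\|_s^{2^s}=\lim_{N_s\to\infty}\E_{u_s\in[N_s]^r}\cdots\lim_{N_1\to\infty}\E_{u_1\in[N_1]^r}\int\prod_{\varepsilon\in\{0,1\}^s}T^{\varepsilon_1u_1+\cdots+\varepsilon_su_s}h\ud\mu .
\end{equation}
The boxes here may be replaced by any F\o lner sequences. The factor $\mc Z_s$ is characterized by the property that $\E(h|\mc Z_s)=0$ if and only if $\|h\|_{s+1}=0$. Let $\mc Z_\infty=\bigvee_s\mc Z_s$. We call $h$ \emph{null} for $T$ if $\|h\|_s=0$ for all $s$, or equivalently if $\E(h|\mc Z_\infty)=0$. We need the following standard estimate.

\begin{lemma}\label{lem:vdc}
Let $a_1,\ldots,a_k$ be distinct integers, and let $h_1,\ldots,h_k$ be bounded real functions with $h_1$ null for $T$. Then
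\[
\lim_{N\to\infty}\E_{u\in[N]^r}\Big(\int\prod_{i=1}^kT^{a_iu}h_i\ud\mu\Big)^2=0 .
\]
\end{lemma}

\begin{proof}
The square is the corresponding correlation of the functions $h_i\otimes h_i$ for $T\times T$. The function $h_1\otimes h_1$ is null, since $\|h_1\otimes h_1\|_s\leq\|h_1\|_{s+1}^2$. So it suffices to treat the average without the square, and we may assume $k\geq2$. Repeated use of the van der Corput inequality bounds this average, in the limit, by a multiple of the box seminorm of $h_1$ along the subgroups $(a_i-a_1)\Z^r$, $2\leq i\leq k$; see \cite{Host,TZ}. Box seminorms do not decrease when a subgroup is added to the list. If the list has at least two entries, then passing to a finite-index subgroup in one entry increases the seminorm by at most a constant factor. The bound is therefore $O(\|h_1\|_k)=0$.
\end{proof}

From now on $\Omega=\{0,1\}^{\Z^d}$, and $\mu$ is the law of an invariant random set $\Lambda$. Let $(T^v\omega)(t)=\omega(t+v)$, and let $R_\gamma\omega=\omega\circ\gamma$ for $\gamma\in\SL_d(\Z)$. Then $T^vR_\gamma=R_\gamma T^{\gamma v}$. Consequently, if $h_1,\ldots,h_k$ are invariant under all the maps $R_\gamma$, then
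\begin{equation}\label{eq:inv}
\int\prod_{i=1}^kT^{v_i}h_i\ud\mu=\int\prod_{i=1}^kT^{\gamma v_i}h_i\ud\mu\qquad\text{for all }\gamma\in\SL_d(\Z).
\end{equation}

\begin{lemma}\label{lem:null}
Let $h_1,\ldots,h_k$ be bounded real $\SL_d(\Z)$-invariant functions, with $h_1$ null for $T$, and let $v_1,\ldots,v_k\in\Z^d$ be distinct. Then $\int\prod_iT^{v_i}h_i\ud\mu=0$.
\end{lemma}

\begin{proof}
First let $a_1,\ldots,a_k$ be distinct integers, and put $C(u)=\int\prod_iT^{a_iu}h_i\ud\mu$ for $u\in\Z^d$. The group $\SL_d(\Z)$ is transitive on primitive vectors, so by \eqref{eq:inv} the function $C$ is constant on them. Primitive vectors have positive density in $[N]^d$. By Lemma \ref{lem:vdc} with $r=d$, this constant is $0$.

Now fix a primitive vector $u$, and consider the $\Z$-action generated by $T^u$. We apply the previous paragraph with $2^s$ copies of $h_1$. It shows that the integral in \eqref{eq:seminorm}, for this action and $h=h_1$, vanishes at every $(n_1,\ldots,n_s)\in\Z^s$ for which the $2^s$ numbers $\varepsilon_1n_1+\cdots+\varepsilon_sn_s$ are distinct. The remaining tuples lie on finitely many hyperplanes, which do not contribute to the limits. Hence $h_1$ is null for $T^u$, and so is each translate of $h_1$.

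Finally, choose a linear form $\ell:\Z^d\to\Z$ taking distinct values at $v_1,\ldots,v_k$. Since $d\geq2$, there is a primitive vector $u$ with $\ell(u)=0$. The map $v\mapsto v+n\ell(v)u$ lies in $\SL_d(\Z)$, so \eqref{eq:inv} gives
\[
\int\prod_iT^{v_i}h_i\ud\mu=\int\prod_i(T^u)^{\ell(v_i)n}\,(T^{v_i}h_i)\ud\mu\qquad\text{for all }n\in\Z .
\]
By Lemma \ref{lem:vdc} with $r=1$, this quantity is $0$.
\end{proof}

\noindent Let $f(\omega)=\omega(0)$, and let $f_\infty:\Omega\to[0,1]$ be a Borel version of $\E(f|\mc Z_\infty)$.

\begin{proposition}\label{prop:HK}
For every finite set $S\subset\Z^d$ and every $\gamma\in\SL_d(\Z)$ we have
\[
\PP(S\subset\Lambda)=\int\prod_{t\in S}T^{\gamma t}f_\infty\ud\mu .
\]
\end{proposition}

\begin{proof}
The maps $R_\gamma$ preserve the seminorms \eqref{eq:seminorm}, because these do not depend on the F\o lner sequences. Hence they preserve $\mc Z_\infty$. Since $f$ is $\SL_d(\Z)$-invariant, so are $f_\infty$ and the null function $f-f_\infty$. We have $\PP(S\subset\Lambda)=\int\prod_{t\in S}T^tf\ud\mu$. By Lemma \ref{lem:null} we may replace the factors $f$ by $f_\infty$ one at a time. Then we apply \eqref{eq:inv}.
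\end{proof}

\noindent In particular, if $T$ is weakly mixing then $f_\infty$ is constant and $\Lambda$ is a Bernoulli set. For $d\geq3$ this is \cite[Corollary 1.3]{FM}.

By a \emph{nilsequence} we mean a function $\Z^d\to[0,1]$ of the form $v\mapsto F(p(v)\Gamma)$, where $G/\Gamma$ is a filtered nilmanifold, $p\in\poly(G_\bullet)$, and $F:G/\Gamma\to[0,1]$ is continuous. Let $\mu=\int\mu_y\ud y$ be the ergodic decomposition of $\mu$ under the translations $T$. The structure theory enters through the following lemma.

\begin{lemma}\label{lem:structure}
For almost every $y$ there are Borel functions $f_j:\Omega\to[0,1]$, $j\geq1$, such that $\|f_j-f_\infty\|_{L^1(\mu_y)}\leq2^{-j}$, and such that $v\mapsto f_j(T^v\omega)$ is a nilsequence for $\mu_y$-almost every $\omega$.
\end{lemma}

\begin{proof}
The dual functions span a dense subspace of $L^2(\mc Z_s)$, and a dual function for $\mu$ is a dual function for almost every $\mu_y$. Hence $\E(f|\mc Z_s)$ is measurable with respect to the factor $\mc Z_s$ of $(\Omega,\mu_y,T)$, for almost every $y$ (as in \cite[\S3]{CFH}). By martingale convergence, these functions tend to $f_\infty$ in $L^1(\mu_y)$ for almost every $y$.

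For an ergodic $\Z^d$-system, the factor $\mc Z_s$ is an inverse limit of nilsystems. This is the structure theorem of \cite{HK} in its version for $\Z^d$; see \cite{Gri}, or \cite[Theorem 5.12]{CS}, which rests on \cite[Theorem 5.1]{CGS}. We can therefore take $f_j$ to be a continuous $[0,1]$-valued function on a nilsystem factor of $(\Omega,\mu_y,T)$.

An orbit in a nilsystem is the image of a map $v\mapsto b_1^{v_1}\cdots b_d^{v_d}b_0$ into a nilpotent Lie group. By \cite[\S1.11]{Lei1}, after embedding the nilmanifold in a larger one, we may take this group to be connected and simply connected. The map is then of the form \eqref{eq:poly} for the lower central series. Extending the continuous function to the larger nilmanifold gives a nilsequence.
\end{proof}

\section{Nilsequences factor through towers of irrational polynomial maps}\label{sec:factor}

\noindent The nilsequences supplied by Lemma \ref{lem:structure} come from unrelated nilmanifolds. Our goal in this section is to place them on a single pro-nilmanifold, in such a way that the polynomial map at each level has the following property. It is a qualitative version of the irrationality introduced by Green and Tao \cite{GT}.

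\begin{defn}\label{def:irr}
Let $G/\Gamma$ be a filtered nilmanifold and let $i\geq1$. A \emph{character of level $i$} is a rational linear form on $\mk g_i$ that vanishes on $\mk g_{i+1}$, and on $[\mk g_a,\mk g_b]$ whenever $a,b\geq1$ and $a+b=i$. A map $p$ as in \eqref{eq:poly} is \emph{irrational} if $p(0)=\id$ and, for every $i\geq1$ and every non-zero character $\chi$ of level $i$, there is $c$ with $|c|=i$ and $\chi(Z_c)\notin\Q$.
\end{defn}

\noindent The next lemma is a relative form of the factorization argument of \cite{GT}. It absorbs one more nilsequence while leaving the level already constructed unchanged. We use standard facts on rational structures, for which we refer to \cite[Chapter 5]{CG}.

\begin{lemma}\label{lem:refine}
Let $G/\Gamma$ be a filtered nilmanifold, let $p\in\poly(G_\bullet)$ be irrational, and let $\phi$ be a nilsequence. Then there are a filtered nilmanifold $G'/\Gamma'$, a bonding map $\theta:G'\to G$, an irrational $p'\in\poly(G'_\bullet)$ with $\theta\circ p'=p$, an integer $q\geq1$, and a continuous function $F':(\Z/q\Z)^d\times G'/\Gamma'\to[0,1]$, such that
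\[
\phi(v)=F'(v\bmod q,\ p'(v)\Gamma')\qquad\text{for all }v\in\Z^d .
\]
\end{lemma}

\begin{proof}
Write $\phi(v)=F(b(v)\Delta)$, where $H/\Delta$ is a filtered nilmanifold and $b\in\poly(H_\bullet)$. Replacing $b$ by $b(0)^{-1}b$ and translating $F$, we may assume that $b(0)=\id$. Give $G\times H$ the rational structure defined by $\Gamma\times\Delta$, and let $\theta$ be the projection to $G$. We consider pairs $(L_\bullet,w)$ with the following properties.
\begin{enumerate}
\item $L_\bullet$ is a filtration, as in Definition \ref{def:nil}, of a connected rational subgroup $L\leq G\times H$, and $\theta(L_i)=G_i$ for all $i$.
\item $w\in\poly(L_\bullet)$ and $w(0)=\id$.
\item $(p,b)=w\cdot(\id,\rho)$, where $\rho:\Z^d\to H$ is such that $\log\rho$ is a polynomial with rational coefficients.
\end{enumerate}
One such pair is given by the diagonal product $w=(p,b)$, with $L_i=G_i\times H_i$. Choose a pair that minimizes $\sum_{i\geq1}\dim L_i$. We claim that $w$ is then irrational.

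Write $\log w=\sum_ct^cW_c$, and let $\mk l_i$ be the Lie algebra of $L_i$. Suppose that $\chi$ is a non-zero character of level $i$ on $\mk l_i$ with $\chi(W_c)\in\Q$ for all $|c|=i$. Let $\mk k=\mk l_i\cap\ker\mathrm{d}\theta$, which is a rational subspace. If $\chi$ vanished on $\mk k$, then by (1) it would descend to a non-zero character of level $i$ on $\mk g_i$. Since $\theta\circ w=p$, this would contradict the irrationality of $p$. So there is a rational $K\in\mk k$ with $\chi(K)=1$. Put
\[
r(t)=\sum_{|c|=i}t^c\chi(W_c)\,K,\qquad w'=w\cdot\exp(-r).
\]
Let $\mk l'_i=\ker\chi$, let $\mk l'_j=\mk l_j$ for the other $j\geq1$, and let $\mk l'_0=\mk l'_1$. The vanishing conditions on $\chi$ say precisely that these subspaces again define a filtration $L'_\bullet$, and it is rational. It satisfies (1), because $\mk l_i=\mk l'_i\oplus\R K$ and $\mathrm{d}\theta(K)=0$.

Since $W_0=0$, the Baker--Campbell--Hausdorff formula shows that $\log w'$ and $\log w-r$ differ only in terms of degree greater than $i$. The coefficients of degree $i$ of $\log w'$ are thus $W_c-\chi(W_c)K\in\mk l_i'$. For $j\neq i$, its coefficients of degree $j$ lie in $\mk l_j$, since $w'\in\poly(L_\bullet)$. This gives (2) for $(L'_\bullet,w')$. Finally, $\exp(r)$ takes values in $\{\id\}\times H$ and $r$ has rational coefficients, so (3) holds with $\exp(r)\rho$ in place of $\rho$. This contradicts minimality, and the claim follows.

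The map $(v,z)\mapsto\log\big(\rho(v)^{-1}\rho(v+z)\big)$ is a polynomial with rational coefficients that vanishes for $z=0$. The set $\log\Delta$ contains the integer span of some rational basis. Hence there is $q\geq1$ such that $\rho(v)\Delta$ depends only on $v\bmod q$. There are then only finitely many groups $\rho(v)\Delta\rho(v)^{-1}$, and each is commensurable with $\Delta$. Let $\Delta'$ be their intersection, and put
\[
G'_\bullet=L_\bullet,\qquad\Gamma'=L\cap(\Gamma\times\Delta'),\qquad p'=w .
\]
Then $\Gamma'$ is a lattice in $G'=L$ defining the same rational structure as before, and $\theta$ restricts to a bonding map. The formula $F'(v\bmod q,(x,h)\Gamma')=F(h\rho(v)\Delta)$ gives a well-defined continuous function. By (3), it has the required property.
\end{proof}

\begin{proposition}\label{prop:tower}
Let $\phi_1,\phi_2,\ldots$ be nilsequences. Then there is a pro-nilmanifold $X=\varprojlim X_j$, with $X_j=G^{(j)}/\Gamma^{(j)}$, and there are irrational maps $p^{(j)}\in\poly(G^{(j)}_\bullet)$ compatible with the bonding maps, integers $q_j\geq1$, and continuous functions $F_j:(\Z/q_j\Z)^d\times X_j\to[0,1]$, such that $\phi_j(v)=F_j(v\bmod q_j,\,p^{(j)}(v)\Gamma^{(j)})$ for all $j$ and $v$.
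\end{proposition}

\begin{proof}
Start from the trivial group, and apply Lemma \ref{lem:refine} to $\phi_1,\phi_2,\ldots$ in turn.
\end{proof}

\section{Irrational polynomial maps have equidistributed affine orbits}\label{sec:equi}

\noindent We shall average over $\SL_d(\Z)$ by means of a polynomial parametrization. By Gaussian elimination, every element of $\SL_d(\R)$ is a product of a bounded number of elementary matrices $I+sE_{ij}$, $i\neq j$. We can therefore fix a product
\[
\tau(n)=(I+n_1E_{i_1j_1})\cdots(I+n_mE_{i_mj_m})
\]
such that $\tau(\R^m)=\SL_d(\R)$. The entries of $\tau$ are integer polynomials, and $\tau(qn)\equiv I\bmod q$ for all $n\in\Z^m$.

We use the following criterion of Leibman \cite{Lei2}, combined with Weyl's theorem.

\begin{theorem}\label{thm:leibman}
Let $N$ be a connected, simply connected nilpotent Lie group with a lattice $\Sigma$, and let $P:\Z^r\to N$ be such that $\log P$ is a polynomial. Suppose that for every non-trivial continuous homomorphism $\eta:N\to\R$ with $\eta(\Sigma)\subset\Z$, the polynomial $\eta\circ P$ has an irrational coefficient other than its constant term. Then $P(n)\Sigma$ is well distributed in $N/\Sigma$.
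\end{theorem}

\noindent For multi-indices $a,b$ with $|a|=|b|$, define integer polynomials $\kappa_{ab}$ in the entries of a matrix $\gamma$ by
\[
(\gamma t)^b=\sum_{a:\,|a|=|b|}\kappa_{ab}(\gamma)\,t^a .
\]
These are the matrix coefficients of $\SL_d(\R)$ on the spaces of homogeneous polynomials of degree $0,1,2,\ldots$. These representations are absolutely irreducible, and since $d\geq2$ they have distinct dimensions. By the Frobenius--Schur theorem, \emph{the functions $\kappa_{ab}$ are linearly independent on $\SL_d(\R)$}.

\begin{proposition}\label{prop:equi}
Let $X=G/\Gamma$ be a filtered nilmanifold and let $p\in\poly(G_\bullet)$ be irrational. Fix $q\geq1$, $x_0\in\Z^d$ and $\gamma_0\in\SL_d(\Z)$. For $(x,n)\in\Z^d\times\Z^m$, let $P(x,n)\in\poly(G_\bullet)$ be the map
\[
t\mapsto p\big(x_0+qx+\gamma_0\tau(qn)t\big).
\]
Then $P(x,n)\poly(\Gamma)$ is well distributed in $\mc P(X)$.
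\end{proposition}

\begin{proof}
The map $\log P$ is a polynomial with values in $\mk p$. By Theorem \ref{thm:leibman}, it suffices to derive a contradiction from the existence of a non-trivial continuous homomorphism $\eta:\poly(G_\bullet)\to\R$, integral on $\poly(\Gamma)$, such that all non-constant coefficients of $\eta\circ P$ are rational.

Such a homomorphism has the form
\[
\eta\Big(\exp\sum_at^aY_a\Big)=\sum_a\chi_a(Y_a),
\]
where the $\chi_a$ are linear forms on $\mk g_{|a|}$, not all zero. They are rational, because $\poly(\Gamma)$ contains a power of $\exp(t^aY)$ for each rational $Y\in\mk g_{|a|}$. If $k,l\geq0$ and $k+l=|a|$, then $t^a$ is a product of monomials of degrees $k$ and $l$. Since the differential of $\eta$ vanishes on $[\mk p,\mk p]$, it follows that
\begin{equation}\label{eq:brackets}
\chi_a\big([\mk g_k,\mk g_l]\big)=0\qquad\text{whenever }k,l\geq0\text{ and }k+l=|a| .
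\end{equation}

Write $p$ as in \eqref{eq:poly}. By the binomial theorem,
\[
\log p(x+\gamma t)=\sum_{|a|=|b|}\ \sum_{c}\binom{b+c}{b}\,x^c\,\kappa_{ab}(\gamma)\,t^aZ_{b+c}.
\]
Therefore
\[
\eta\big(P(x,n)\big)=\sum_{|a|=|b|}\ \sum_{c}\binom{b+c}{b}\chi_a(Z_{b+c})\cdot(x_0+qx)^c\,\kappa_{ab}\big(\gamma_0\tau(qn)\big).
\]
The map $n\mapsto\gamma_0\tau(qn)$ sends $\R^m$ onto $\SL_d(\R)$. Hence the polynomials $(x_0+qx)^c\kappa_{ab}(\gamma_0\tau(qn))$ are linearly independent. They have integer coefficients, and the one with $a=b=c=0$ is the constant $1$. A real combination of linearly independent rational polynomials can have rational coefficients only if all the scalars are rational. Our assumption on $\eta\circ P$ thus gives $\chi_a(Z_{b+c})\in\Q$ whenever $|b|=|a|$ and $b+c\neq0$. In other words,
\begin{equation}\label{eq:rational}
\chi_a(Z_c)\in\Q\qquad\text{whenever }|c|\geq\max(|a|,1).
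\end{equation}

Choose $a$ with $\chi_a\neq0$, and let $i\geq|a|$ be the largest index such that $\chi_a$ is non-zero on $\mk g_i$. We have $i\geq1$, because $\mk g_0=\mk g_1$. The restriction $\chi$ of $\chi_a$ to $\mk g_i$ vanishes on $\mk g_{i+1}$. If $k+l=i$, then $[\mk g_k,\mk g_l]\subset[\mk g_{k'},\mk g_{l'}]$ for some $k'\leq k$ and $l'\leq l$ with $k'+l'=|a|$. So $\chi$ vanishes on $[\mk g_k,\mk g_l]$ by \eqref{eq:brackets}. Thus $\chi$ is a non-zero character of level $i$, and \eqref{eq:rational} contradicts the irrationality of $p$.
\end{proof}

The reduction map $\SL_d(\Z)\to\SL_d(\Z/q\Z)$ is surjective. For each $q$, fix a set $\mc R_q\subset\SL_d(\Z)$ on which it is bijective. Let $\sigma_{q,N}$ be the law of $\gamma_0\tau(qn)$, where $\gamma_0\in\mc R_q$ and $n\in[N]^m$ are independent and uniform.

\begin{corollary}\label{cor:equi}
Let $X$ and $p$ be as in Proposition \ref{prop:equi}, let $q\geq1$, and let $M_N\to\infty$. Let $\alpha_N$ be the random affine map $t\mapsto x+\gamma t$, where $x$ is uniform in $[M_N]^d$ and $\gamma$ is independent of $x$ with law $\sigma_{q,N}$. Then, as $N\to\infty$, the law of
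\[
\big(\alpha_N\bmod q,\ (p\circ\alpha_N)\poly(\Gamma)\big)
\]
converges weakly to the product of the Haar measures on $\ASL_d(\Z/q\Z)\times\mc P(X)$.
\end{corollary}

\begin{proof}
The first coordinate is determined by $\gamma_0$ and by $x\bmod q$, so it is asymptotically uniform. Conditionally on these data, the second coordinate is the sequence of Proposition \ref{prop:equi}, sampled on a box in $\Z^{d+m}$ whose side lengths all tend to infinity.
\end{proof}

\section{A representation theorem for invariant random sets}\label{sec:main}

\noindent We now have all the ingredients for Theorem \ref{thm:main}. We treat its two directions separately, starting with the ergodicity of the models.

\begin{lemma}\label{lem:ergodic}
For every pro-nilmanifold $X$ and every Borel function $F$, the random set $\Lambda(X,F)$ is ergodic.
\end{lemma}

\begin{proof}
It suffices to show that $\ASL_d(\Z)$ acts ergodically on the triples $(A,g,U)$. The translations act on $U$ in a mixing way, so an invariant function does not depend on $U$. Ergodicity also passes to inverse limits. We are thus reduced to the action on $\ASL_d(\Z/q\Z)\times\mc P(X)$, for a filtered nilmanifold $X=G/\Gamma$.

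In the coordinates $(Z_c)_{c\neq0}$, the maps with $p(0)=\id$ that are not irrational lie in a countable union of proper affine subspaces. Hence $p(0)^{-1}p$ is irrational for Haar-almost every $p\in\poly(G_\bullet)$. For such a $p$ and any $A\in\ASL_d(\Z/q\Z)$, we apply Corollary \ref{cor:equi} to $p(0)^{-1}p$, and then translate on the left by $(A,p(0))$. This shows that the law of $(A\circ\alpha_N,(p\circ\alpha_N)\poly(\Gamma))$ tends to the Haar measure.

It follows that for every continuous function $\Phi$, the averages of the translates of $\Phi$ by $\alpha_N$ converge to $\int\Phi$ almost everywhere, and hence in $L^2$. These averaging operators are contractions, so the same convergence holds for every $\Phi\in L^2$. They fix every invariant function, so such functions are constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:ergodic} gives one direction. For the other, let $\Lambda$ be an ergodic invariant random set with law $\mu$, and keep the notation of Section \ref{sec:HK}. For a finite set $S\subset\Z^d$, put
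\[
I_y^{q,N}(S)=\E_{\gamma\sim\sigma_{q,N}}\int\prod_{t\in S}T^{\gamma t}f_\infty\ud\mu_y .
\]
This is a measurable function of $y$ with values in $[0,1]$. By Proposition \ref{prop:HK},
\begin{equation}\label{eq:average}
\int I_y^{q,N}(S)\ud y=\PP(S\subset\Lambda)\qquad\text{for all }q\text{ and }N .
\end{equation}

Fix $y$ for which the conclusion of Lemma \ref{lem:structure} holds, and let $f_j$ be the functions given there. By the pointwise ergodic theorem, we can choose $\omega\in\Omega$ with two properties. Firstly, each $\phi_j(v)=f_j(T^v\omega)$ is a nilsequence. Secondly, $\E_{x\in[M]^d}\,h(T^x\omega)\to\int h\ud\mu_y$ as $M\to\infty$, whenever $h$ is a finite product of translates of some $f_j$ or is one of the functions $|f_j-f_l|$. Apply Proposition \ref{prop:tower} to the $\phi_j$. We obtain a pro-nilmanifold $X$, integers $q_j$, and functions $F_j$, which we view as functions on $\wh\Z^d\times X$. Let $A$ and $g$ be as in Definition \ref{def:model}.

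Let $q$ be a multiple of $q_j$. We apply Corollary \ref{cor:equi} to $p^{(j)}$ and to the continuous function $\prod_{t\in S}F_j(At,g(t))$. At the point associated with the affine map $t\mapsto x+\gamma t$, this function equals $\prod_{t\in S}\phi_j(x+\gamma t)$. Since $\sigma_{q,N}$ has finite support, we can choose $M_N$ so large that, for every $\gamma$ in this support, the average of this product over $x\in[M_N]^d$ is within $1/N$ of $\int\prod_{t\in S}T^{\gamma t}f_j\ud\mu_y$. We deduce that
\begin{equation}\label{eq:limit}
\lim_{N\to\infty}\E_{\gamma\sim\sigma_{q,N}}\int\prod_{t\in S}T^{\gamma t}f_j\ud\mu_y=\E\prod_{t\in S}F_j(At,g(t)).
\end{equation}

For $j<l$ we argue in the same way with $p^{(l)}$ and the function $|F_j-F_l|(A0,g(0))$, using that the bonding maps send $p^{(l)}$ to $p^{(j)}$. Each pair $(At,g(t))$ is Haar distributed on $\wh\Z^d\times X$, so we obtain
\[
\|F_j-F_l\|_{L^1(\wh\Z^d\times X)}=\|f_j-f_l\|_{L^1(\mu_y)} .
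\]
Hence the $F_j$ converge in $L^1$ to a Borel function $F$ with values in $[0,1]$, and $\|F_j-F\|_{L^1}\leq2^{-j}$. Let $\nu_y$ be the law of $\Lambda(X,F)$, and write
\[
J_y(S)=\PP\big(S\subset\Lambda(X,F)\big)=\E\prod_{t\in S}F(At,g(t)).
\]
In \eqref{eq:limit}, replacing $f_j$ by $f_\infty$ changes each integral by at most $|S|2^{-j}$, and replacing $F_j$ by $F$ changes the right side by at most the same amount. Therefore
\[
\limsup_{N\to\infty}\big|I_y^{q,N}(S)-J_y(S)\big|\leq2|S|\,2^{-j}\qquad\text{whenever }q_j\mid q .
\]
Taking $q=k!$, we conclude that for almost every $y$ and all $S$,
\[
J_y(S)=\lim_{k\to\infty}\limsup_{N\to\infty}I_y^{k!,N}(S)=\lim_{k\to\infty}\liminf_{N\to\infty}I_y^{k!,N}(S).
\]

The numbers $J_y(S)$ determine $\nu_y$, by inclusion--exclusion. So the last formula shows that $\nu_y$ depends measurably on $y$, although $X$ and $F$ were not chosen measurably. Combining the formula with \eqref{eq:average}, Fatou's lemma and bounded convergence, we get $\int J_y(S)\ud y=\PP(S\subset\Lambda)$ for all $S$. Thus $\mu=\int\nu_y\ud y$. Every $\nu_y$ is $\ASL_d(\Z)$-invariant and $\mu$ is ergodic, so $\nu_y=\mu$ for almost every $y$. Any one such $y$ gives the required representation.
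\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:approx}]
Write $\Lambda=\Lambda(X,F)$. Choose a continuous $[0,1]$-valued function $F'$ that factors through some $(\Z/q\Z)^d\times X_j$ and satisfies $\|F-F'\|_{L^1}\leq\epsilon$, and put $X'=X_j$. Construct $\Lambda$ and $\Lambda'$ from the same variables $A$, $g$, $U$. This coupling is invariant, and $\PP(0\in\Lambda\triangle\Lambda')=\|F-F'\|_{L^1}$.
\end{proof}

\begin{remark}
The argument in \cite{FM} looks for $\ASL_d(\Z)$-equivariant nilfactors inside the given system, and this leads to cocycles over the space of ergodic components. Here we use only one component, and we construct the equivariant spaces $\ASL_d(\Z/q\Z)\times\mc P(X_j)$ in an extension of the system. For this reason no cocycles appear in Definition \ref{def:model}. The idea of averaging over the symmetries of a process and computing the limit on a nilmanifold was used for dilations of $\Z$ in \cite{Fra}, and limit formulas of this kind go back to work including \cite{Zie}. For $d=1$, the spaces $\mc P(X)$ are the nilmanifolds of polynomial orbits studied in \cite[Chapter 14]{HKbook}.
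\end{remark}

\begin{remark}
We do not solve Marklof's problem in $\R^d$. Proposition \ref{prop:farey} shows that its answer must differ in kind from Theorem \ref{thm:main}. On $\Z^d$, weak mixing forces independence. On $\R^d$, there is a mixing invariant process that is not Poisson, and it arises from a homogeneous space of a larger simple group. Any classification in $\R^d$ will have to include processes of this type.
\end{remark}

\end{document}
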